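\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Alg}{\overline{\mathbb Q}}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\SO}{\mathrm{SO}(3)}

\title{Monochromatic triangles in three-colored space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every three-coloring of three-dimensional Euclidean space contains a monochromatic congruent copy of every non-degenerate triangle.
\end{abstract}

\section{Introduction}

Several long-standing questions of \textit{combinatorial geometry} ask which figures survive when a space is split into a few colors. The model case is the Hadwiger--Nelson problem on the least number $\chi(\R^d)$ of colors in a coloring of $\R^d$ without monochromatic pairs at distance one. In the plane, the upper bound is $7$, while the lower bound stood at $4$ until de Grey~\cite{deGrey} raised it to $5$, and OpenAI~\cite{OpenAI} recently raised it to $6$. The latter proof begins by turning an arbitrary coloring into a measurable one. Reductions of this kind are also due to Davies~\cite{Davies} for $d\ge4$ and to Koshelev, Kupavskii, and Voronov~\cite{KKV} for $d=3$.

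\textit{Euclidean Ramsey theory}, initiated by Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus \cite{ERT1,ERT3}, replaces the pair with a larger configuration. Given a triangle\footnote{A triangle is a set of three points. It is \textit{non-degenerate} if they are not collinear.} $T$, let $\chi(\R^d,T)$ be the least number of colors in a coloring of $\R^d$ without monochromatic congruent copies of $T$. Frankl and R\"odl~\cite{FR} proved that this number tends to infinity with $d$ whenever $T$ is non-degenerate, but the dimension required by their argument depends on the shape of $T$. In low dimensions, much less is known. An equilateral triangle can be avoided in the plane with two colors, and Erd\H{o}s et al.\ conjectured that no other triangle can, see~\cite{RS} for recent progress. In space, they showed that $\chi(\R^3,T)\ge3$ for every non-degenerate $T$, see~\cite{ERT1}. As for three colors, B\'ona~\cite{Bona} proved that $\chi(\R^3,T)\ge4$ for the triangle with angles $30^\circ,60^\circ,90^\circ$, and in 1996 B\'ona and T\'oth~\cite{BT} extended this to all right triangles, see also Graham's survey~\cite{Graham}. As far as we know, the question whether the right angle is needed here has remained open since then, even in the equilateral case.

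In this paper, we answer this question for all shapes. No regularity of the color classes is assumed.

\begin{Theorem}\label{main}
Let $T$ be a non-degenerate triangle. Then every three-coloring of $\R^3$ contains a monochromatic congruent copy of $T$. In other words, $\chi(\R^3,T)\ge4$.
\end{Theorem}

The equilateral triangle shows that the dimension cannot be lowered. Our second result, which holds for any number of colors, reduces the problem to measurable colorings. We say that a Borel coloring of $\R^3$ \textit{weakly avoids} $T$ if the rigid motions that send $T$ to a monochromatic triple form a set of Haar measure zero.

\begin{Theorem}\label{transfer}
Let $T$ be a non-degenerate triangle. Then $\chi(\R^3,T)\le k$ if and only if some Borel $k$-coloring of $\R^3$ weakly avoids $T$.
\end{Theorem}

To deduce Theorem~\ref{main}, we first show that a three-coloring that weakly avoids $T$ must consist of layers whose colors repeat cyclically. As in~\cite{OpenAI}, we study the coloring around a point through weak limits and Fourier decay. Then we find a copy of $T$ inside one layer. This step is a measurable counterpart of Floyd's theorem~\cite{Floyd} that a continuous function on the two-sphere is constant on a rotated copy of any three given points, and we borrow from him the idea of playing two involutions against each other. The proof of Theorem~\ref{transfer} follows the scheme developed for pairs of points in~\cite{OpenAI,KKV}. It relies on the rigidity theorem of~\cite{OpenAI}, which we quote as Theorem~\ref{rigidity} and extend to transcendental coordinates.

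From now on, a \textit{copy} means a congruent copy. Equalities and inclusions between measurable objects are understood up to null sets, and $H^1$ stands for the Sobolev space $W^{1,2}$.

\section{Preliminaries}

Throughout the paper, $T=\{x_0,y_0,z_0\}$ is a non-degenerate triangle with sides $a=|y_0z_0|$, $b=|z_0x_0|$, $c=|x_0y_0|$, labeled so that the angle at $y_0$ is acute. We begin with two facts about functions on the space of its copies, and then we turn to colorings of spheres.

\subsection{The space of copies}

Let $G$ be the group of orientation-preserving isometries of $\R^3$ with its two-sided Haar measure. We identify $g\in G$ with the copy $(x,y,z)=(gx_0,gy_0,gz_0)$. Let $H_x$ be the group of rotations about the line $y_0z_0$. Right multiplication by $H_x$ fixes $y$ and $z$ and moves $x$ along a circle. We call its orbits \textit{$x$-circles} and write $\partial_x$ for the (distributional) derivative along them. The same notation is used for $y$ and $z$. The groups $H_x$ and $H_z$ generate all rotations about $y_0$, and the three groups together generate $G$. Hence, a locally integrable function annihilated by $\partial_x$ and $\partial_z$ depends only on $y$, and it is constant if it is also annihilated by $\partial_y$.

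For a function of $(x,y)$ alone, $d_x$ denotes its differential in $x$ along the sphere of radius $c$ centered at $y$, and $d_y$ is defined symmetrically. Since $x$-circles pass through each point of this sphere in all directions, an identity for $d_x$ is equivalent to the corresponding identity for $\partial_x$. We also use the standard fact that for $u,v\in L^1_\loc(G)$, the equality $\partial_xu=v$ holds if and only if, on almost every $x$-circle, $u$ agrees with an absolutely continuous function whose derivative is $v$.

\begin{Lemma}\label{convergence}
Let $u_k\in L^1_\loc(G)$. If the increments $u_k(\cdot\,h)-u_k$ converge in $L^1_\loc$ uniformly in $h\in H_x\cup H_y\cup H_z$, then $u_k-c_k$ converges in $L^1_\loc$ for some constants $c_k$.
\end{Lemma}

\begin{proof}
The compact sets $(H_xH_yH_z)^j$ cover $G$, so by Baire's theorem every compact subset of $G$ lies in one of them. Therefore, the increments converge uniformly for $h$ in any compact set. Let $c_k$ be the mean of $u_k$ over a fixed bounded open set $O$. Then $u_k(g)-c_k$ is the mean of $u_k(g)-u_k(gh)$ over $h\in g^{-1}O$, and the claim follows.
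\end{proof}

\begin{Lemma}\label{splitting}
Let $\gamma(x,y)$ and $\gamma'(z,y)$ be locally integrable functions such that $\partial_y(\gamma+\gamma')=0$. Then $\gamma(x,y)=u(x)+v(y)$ for some locally integrable $u$ and $v$.
\end{Lemma}

\begin{proof}
First, we assume that both functions are smooth. Let $e,e'$ be the unit vectors pointing from $y_0$ to $x_0$ and $z_0$, and let $\nu$ be a unit vector orthogonal to both. Fix $y$ and write $x=y+cRe$, $z=y+aRe'$ with $R\in\SO$. The $y$-circle passes through $y$ in the direction $R\nu$. Let $\varphi(R)$ be the derivative of $\gamma(x,\cdot)$ in this direction. If we multiply $R$ on the right by the rotation through an angle $s$ about $e$, then $x$ stays in place, and so $\varphi$ varies as a linear combination of $\cos s$ and $\sin s$. The same is true for the axis $e'$, because $-\varphi$ is the derivative of $\gamma'(z,\cdot)$.

By the Peter--Weyl theorem, $\varphi$ is a sum of matrix coefficients $R\mapsto\langle Rf,f'\rangle$ in which the real spherical harmonic $f$ has the same property with respect to both axes. If $f$ has degree $l$, this means that
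\[
f(p)=P_l'(e\cdot p)\,(t\cdot p)=P_l'(e'\cdot p)\,(t'\cdot p)\qquad(p\in S^2)
\]
for some $t\perp e$ and $t'\perp e'$, where $P_l$ is the Legendre polynomial. Suppose that $f\neq0$ and $l\ge2$. By the first formula, $f$ vanishes on a circle with axis $e$. By the second one, its zero set is a finite union of circles with axes $e'$ or $t'$. This is impossible, since $e$ is neither parallel nor orthogonal to $e'$. So $l=1$, and $t$ is parallel to $\nu$.

Thus $\varphi(R)=\omega_y(R\nu)$ for a smooth $1$-form $\omega$ on $\R^3$, that is, $d_y\gamma$ is the restriction of $\omega$ to the sphere centered at $x$. Every plane through $y$ is tangent to such a sphere, and hence $d\omega=0$. Writing $\omega=dv$, we conclude that $\gamma(x,y)-v(y)$ depends only on $x$.

In general, left convolution on $G$ preserves all the assumptions, and so $\gamma$ is the $L^1_\loc$-limit of functions $\gamma_k=u_k(x)+v_k(y)$. The increments of $u_k(x)$ vanish for $H_y$ and $H_z$ and coincide with those of $\gamma_k$ for $H_x$. Now Lemma~\ref{convergence} completes the proof.
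\end{proof}

\subsection{Three-colorings of spheres}

We take $\Z_3$ as the set of three colors. Lifting such colors to the integers is a classical device for grids, and the next lemma makes it available on a sphere. Its proof uses an Euler--Lagrange computation of the kind familiar from Hilbert's fourth problem.

\begin{Lemma}\label{lift}
Let $0<\theta<\pi/2$, and let $C:S^2\to\Z_3$ be a Borel coloring such that almost every circle of angular radius $\theta$ meets some color in a set of length zero. Then there is a bounded measurable $h:S^2\to\Z$ such that $h\equiv C\pmod3$ and $|h(p)-h(q)|\le1$ for almost all pairs $p,q$ at angular distance less than $2\theta$.
\end{Lemma}

\begin{proof}
Let $\varepsilon(p,q)\in\{-1,0,1\}$ be congruent to $C(q)-C(p)$. If the circle centered at $o$ misses the color $i$, put $w(p,o)=0$ at its points of color $i+1$ and $w(p,o)=1$ at the remaining ones. Then
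\begin{equation}\label{cocycle}
\varepsilon(p,q)=w(q,o)-w(p,o)
\end{equation}
for almost every $o$ and almost all $p,q$ on its circle. Let $\varepsilon_k$ and $w_k$ be the averages of $\varepsilon(Rp,Rq)$ and $w(Rp,Ro)$ against a smooth approximate identity on $\SO$. They also satisfy~\eqref{cocycle}, and $w_k$ is smooth. Two points $p,q$ at distance between $0$ and $2\theta$ lie on two circles of radius $\theta$, and by continuity the difference $w_k(q,o)-w_k(p,o)$ is always the same for both centers $o$.

Let $t$ be a unit tangent vector at $p$. Letting $q\to p$, we see that the derivative $D(p,t)$ of $w_k(\cdot,o)$ in the direction $t$ is the same for both circles tangent to $t$. The function $D$ is smooth and odd in $t$. Put $\nu=p\times t$, and consider the vector fields on the space of frames $(p,t,\nu)$ that rotate at unit speed as follows: $X$ turns $p$ towards $t$, $Y$ turns $p$ towards $\nu$, and $Z$ turns $t$ towards $\nu$. They satisfy $[Z,X]=Y$ and $[Z,Y]=-X$.

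Take $p,q$ at a small distance $2\ell$. The two short arcs of radius $\theta$ from $p$ to $q$ are obtained from the geodesic by the normal displacements $\pm\eta(s)$, where $\eta(s)=\frac12(\ell^2-s^2)\cot\theta+O(\ell^4)$ for $|s|\le\ell$. The integrals of $D$ over these arcs coincide. The terms of even order in $\eta$ cancel in their difference, and so
\[
0=\int_{-\ell}^{\ell}(\eta\,YD+\eta'ZD)\,ds+O(\ell^4)=\int_{-\ell}^{\ell}\eta\,(YD-XZD)\,ds+O(\ell^4).
\]
Since $\int\eta$ has order $\ell^3$, we get $XZD=YD$. Applying $Z$ to this identity gives $X(Z^2D+D)=0$. Hence, $Z^2D+D$ is an odd function of $\nu$ alone. It has no first Fourier harmonic on any great circle, because the operator $Z^2+1$ annihilates this harmonic. The continuous odd functions with this property form a closed rotation-invariant space. If this space were non-zero, it would contain $P_l(e\cdot\nu)$ for some odd $l$ and unit vector $e$. However, the coefficient of $\cos s$ in $P_l(\cos s)$ is positive for odd $l$.

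Therefore, $Z^2D=-D$, which means that $D$ is a $1$-form on $S^2$. The identity $XZD=YD$ says that this form is closed. So $D=dh_k$, and $\varepsilon_k(p,q)=h_k(q)-h_k(p)$ for almost all pairs at distance less than $2\theta$. If the functions $h_k$ have mean zero, then they are uniformly bounded, since $|\varepsilon_k|\le1$. A weak limit $h$ of a subsequence satisfies $\varepsilon(p,q)=h(q)-h(p)$ for almost all such pairs. In particular, $h-C$ is constant modulo $3$, and it remains to subtract this constant.
\end{proof}

The following consequence is a measurable relative of the theorem of Cherkashin and Voronov~\cite{CV} that a sphere with one forbidden non-antipodal distance requires four colors.

\begin{Corollary}\label{spheres}
Let $\theta_{12},\theta_{23},\theta_{31}$ be the angles of $T$. Let $C_1,C_2,C_3:S^2\to\Z_3$ be Borel colorings such that $C_j(p)\neq C_k(q)$ for almost all pairs $p,q$ at angular distance $\theta_{jk}$. Then each of these colorings is constant.
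\end{Corollary}

\begin{proof}
Each index belongs to two angles, one of which is acute. So Lemma~\ref{lift} gives lifts $h_1,h_2,h_3$. For pairs at distance $\theta_{jk}$, write $h_j(p)-h_k(q)=3N_{jk}+r_{jk}$ with $N_{jk}\in\Z$ and $r_{jk}\in\{1,2\}$. A short move of $p$ along the circle centered at $q$ almost surely changes the left-hand side by at most one, and thus it does not change $N_{jk}$. The same holds for $q$. These two moves generate $\SO$, and so $N_{jk}$ is constant.

The means of the three left-hand sides add up to zero. Hence, the means of $r_{12},r_{23},r_{31}$ add up to a multiple of $3$, that is, to $3$ or to $6$. In both cases, each $r_{jk}$ is constant. Then $h_j(p)-h_k(q)$ is constant, so $h_j(p)$ is invariant under both moves and is constant as well.
\end{proof}

\section{Proof of Theorem~\ref{main}}

In view of Theorem~\ref{transfer}, which we prove in the next section, it suffices to show that no Borel three-coloring weakly avoids $T$. This follows at once from the next two statements.

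\begin{Proposition}\label{layers}
Suppose that $C:\R^3\to\Z_3$ weakly avoids $T$. Then there exist a real function $F\in H^1_\loc(\R^3)$ and a measurable $n:\R^3\to\Z$ such that $|F-n|\le\frac12$ and $n\equiv C\pmod3$.
\end{Proposition}

\begin{Proposition}\label{level}
Let $F\in H^1_\loc(\R^3)$ be real, and let $n:\R^3\to\Z$ be a measurable function such that $|F-n|\le\frac12$. Then $n(x)=n(y)=n(z)$ for a set of copies of $T$ of positive measure.
\end{Proposition}

\begin{proof}[Proof of Proposition~\ref{layers}]
Put $(s_1,s_2,s_3)=(a,b,c)$, and let $\theta_{jk}$ be the angle between the sides $s_j$ and $s_k$. The \textit{profile} $\Phi(o)$ of a point $o\in\R^3$ consists of the nine functions $\Phi_{ij}(p)=\one\{C(o+s_jp)=i\}$ on $S^2$. We equip the set of nine-tuples of $[0,1]$-valued functions with the weak topology of $L^2$, in which it is compact. We claim that almost every profile has two properties.
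\begin{enumerate}
\item[(i)] For $i=C(o)$ and $j\neq k$, we have $\Phi_{ij}(p)\Phi_{ik}(q)=0$ for almost all $p,q$ at angular distance $\theta_{jk}$.
\item[(ii)] There are no distinct colors $i_1,i_2,i_3$ such that the mean of $\Phi_{i_jj}$ exceeds $5/6$ for each $j$.
\end{enumerate}
The first one follows from Fubini's theorem. For the second one, we use Torricelli's configuration, cf.\ the reduction to equilateral triangles in~\cite{ERT3}. If we erect an equilateral triangle outwards on a side of $T$, then the squared distance from its apex to the opposite vertex of $T$ equals $\frac12(a^2+b^2+c^2)+2\sqrt3\operatorname{area}(T)$, whichever side we choose. Hence, there are points $w,q_j,q_j'$ such that $|q_j|=|q_j'|=s_j$ and $\{w,q_j,q_j'\}$ is a copy of $T$ for $j=1,2,3$. Rotate these seven points at random about the origin and translate them by $o$. If (ii) fails, then with positive probability, both $q_j$ and $q'_j$ get the color $i_j$ for every $j$. Whatever the color of $w$ is, one of the three copies is then monochromatic. So (ii) fails only on a null set.

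Let $K_i$ be the closure of the set of profiles $\Phi(o)$ such that $C(o)=i$ and both properties hold. Property (ii) is closed. So is (i), because averaging over circles of radius $\theta\in(0,\pi)$ is a compact operator on $L^2(S^2)$: its eigenvalues $P_l(\cos\theta)$ tend to zero.

Suppose that some $\Phi$ belongs to $K_0\cap K_1\cap K_2$. Then $\sum_i\Phi_{ij}=1$, and (i) holds for all three colors. Let $C_j(p)$ be the first color $i$ with $\Phi_{ij}(p)>0$. By Corollary~\ref{spheres}, these colorings are constants $i_1,i_2,i_3$, which are clearly distinct. Now (i) shows that $\Phi_{i_jk}=0$ for $k\neq j$. Thus $\Phi_{i_jj}=1$ for all $j$, contrary to (ii). So $K_0\cap K_1\cap K_2=\varnothing$.

By compactness, there is a linear map $\Lambda$ to some $\R^M$, given by integrating the components of a profile against finitely many smooth functions, such that $\Lambda K_0\cap\Lambda K_1\cap\Lambda K_2=\varnothing$. Each coordinate of $\Lambda\Phi(o)$ is the convolution of a bounded function with a smooth measure on a sphere. The Fourier transform of such a measure in $\R^3$ is $O(|\xi|^{-1})$, and so $\Lambda\Phi\in H^1_\loc$.

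Put $\delta_i(o)=\operatorname{dist}(\Lambda\Phi(o),\Lambda K_i)$, or $\delta_i=1$ if $K_i$ is empty. The sum of these three functions is bounded away from zero, and $\delta_{C(o)}(o)=0$. Hence, $(\delta_0,\delta_1,\delta_2)/\sum_i\delta_i$ is an $H^1_\loc$ map to the boundary of the standard triangle. We identify this boundary with $\R/3\Z$ so that the side on which the $i$-th coordinate vanishes becomes $[i-\frac12,i+\frac12]$. By a theorem of Bethuel and Zheng~\cite{BZ}, see also~\cite{BBM}, every $H^1$ map from a ball to a circle lifts to a real-valued $H^1$ function, uniquely up to a constant. Exhausting $\R^3$ by balls, we obtain a lift $F$. By construction, $F(o)$ is within $\frac12$ of an integer $n(o)\equiv C(o)$.
\end{proof}

The rest of this section is devoted to Proposition~\ref{level}. Assume the contrary, namely that the sets
\[
A=\{n(x)=n(y)\}\qquad\text{and}\qquad B=\{n(z)=n(y)\}
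\]
are disjoint in $G$. If we were comparing the values of a continuous function, we would look for a connected part of $A$ that separates each pair $(x,y)$ from $(y,x)$. The following notion replaces such separating sets.

Put $r=F-n$. A measurable set $E\subset A$ that depends only on $(x,y)$ is an \textit{$A$-wall} if there is a locally integrable function $W(x,y)$, called its \textit{potential}, such that $W-\frac12\one_E$ is integer-valued and
\begin{equation}\label{wall}
d_x\bigl(W+\one_E\,r(x)\bigr)=\one_E\,d_xF(x),\qquad d_y\bigl(W-\one_E\,r(y)\bigr)=-\one_E\,d_yF(y).
\end{equation}
A potential is unique up to adding an integer. We define \textit{$B$-walls} in the same way, with $z$ in place of $x$.

When $x$ moves, let $\kappa$ be the truncation of $F(x)-n(y)$ to $[-\frac12,\frac12]$. When $y$ moves, let $\kappa$ be the truncation of $F(y)-n(x)$. In both cases, $\kappa=r$ on $A$ and $d\kappa=\one_A\,dF$, where $r$ and $F$ are taken at the moving vertex. This shows that $A$ itself is a wall with potential $\one\{n(x)>n(y)\}+\frac12\one_A$, since the two functions differentiated in~\eqref{wall} are then $\frac12\pm\kappa$. On almost every $x$-circle or $y$-circle, $\kappa$ is absolutely continuous. We call the components of $\{|\kappa|<\frac12\}$ on such a circle \textit{inner arcs}. Note that they lie in $A$.

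\begin{Lemma}\label{walls}
The following statements hold for $A$-walls, and similarly for $B$-walls.
\begin{enumerate}
\item Disjoint unions of two walls and differences of nested walls are walls. If $E$ has potential $W$, then $E^*$ is a wall with potential $-W^*$, where the star denotes the exchange of $x$ and $y$.
\item For integers $k<l$, the truncation of $W$ to $[k,l]$ is a potential of $E\cap\{k<W<l\}$.
\item If $E_k$ are walls and $\one_{E_k}\to\one_E$ almost everywhere, then $E$ is a wall. Its potential is the $L^1_\loc$-limit of suitable potentials of a subsequence.
\item On almost every circle, the indicator of a wall is constant on each inner arc.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first statement is immediate from~\eqref{wall}. For the second one, we truncate the two functions differentiated in~\eqref{wall} and use that $|r|\le\frac12$. For the third one, integrating~\eqref{wall} along circles shows that the increments of the potentials $W_k$ converge as in Lemma~\ref{convergence}. After passing to a subsequence, we can take the constants $c_k$ in that lemma to be integers, and then all the conditions pass to the limit.

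For the last statement, consider the continuous version $\widetilde W$ of $W+\one_E\,r(x)$ on an inner arc of an $x$-circle. We have $\widetilde W\in\Z$ outside $E$ and $\widetilde W-\kappa\in\Z+\frac12$ on $E$. Since $|\kappa|<\frac12$, these two conditions define disjoint closed subsets of the arc. Their union has full measure, so it is the whole arc, and one of them is empty. The case of $y$-circles is similar.
\end{proof}

Let $E$ be an $A$-wall and $E'$ be a $B$-wall, with bounded potentials $W$ and $V$. Put $m=\one_EV$ and $m'=\one_{E'}W$. Since $E$ and $E'$ are disjoint, the product rule on circles gives
\begin{equation}\label{product}
\begin{gathered}
\partial_x\bigl(WV+m\,r(x)\bigr)=m\,\partial_xF(x),\qquad
\partial_z\bigl(WV+m'r(z)\bigr)=m'\partial_zF(z),\\
\partial_y\bigl(WV-(m+m')\,r(y)\bigr)=-(m+m')\,\partial_yF(y).
\end{gathered}
\end{equation}
We use these identities to show that the part of one wall lying on a given side of the other is again a wall.

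\begin{Lemma}\label{cut}
Let $E$ be an $A$-wall, and let $E'$ be a $B$-wall whose potential $V$ takes values in $\{0,\frac12,1\}$. Then $E\cap\{V=1\}$ and $E\cap\{V=0\}$ are $A$-walls. The same holds with the roles of $A$ and $B$ exchanged.
\end{Lemma}

\begin{proof}
These two sets partition $E$, so it is enough to treat the first one. By the second and the third parts of Lemma~\ref{walls}, we may assume that the potential $W$ of $E$ is bounded. In the above notation, $m$ is the indicator of our set.

For $(x,y)\in A$, the $z$-circle avoids $B$, and so $V$ is constant on it. Thus $m$ depends only on $(x,y)$. Moreover, $V$ is constant on every $x$-circle, and also on every inner arc of a $y$-circle, because such an arc avoids $B$. By the last part of Lemma~\ref{walls}, $m$ is constant on inner arcs of both kinds. Consequently, for every smooth $\psi$ with $\psi(\pm\frac12)=0$, the function $m\psi(\kappa)$ is absolutely continuous on almost every circle, and
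\begin{equation}\label{chain}
d\bigl(m\psi(\kappa)\bigr)=m\psi'(\kappa)\,d\kappa,
\end{equation}
where $d$ is either $d_x$ or $d_y$.

On almost every sphere traced by the moving vertex, $\kappa$ belongs to $H^1$. By~\eqref{chain}, the form $m\psi(\kappa)\,d\kappa$ has exterior derivative $m\psi'(\kappa)\,d\kappa\wedge d\kappa=0$. Let $\psi$ tend boundedly to the indicator of $(-\frac12,\frac12)$, and recall that $d\kappa=0$ almost everywhere on $\{|\kappa|=\frac12\}$. We conclude that $m\,dF=m\,d\kappa$ is closed, and hence exact, on this sphere. Its primitive of mean zero is locally integrable on $G$ by the Poincar\'e inequality. The same reasoning applies to $m'$. So we get functions $\alpha_1,\alpha_2$ of $(x,y)$ and $\beta_1,\beta_2$ of $(z,y)$ such that
\begin{align*}
d_x\bigl(\alpha_1+m\,r(x)\bigr)&=m\,d_xF(x),& d_y\bigl(\alpha_2-m\,r(y)\bigr)&=-m\,d_yF(y),\\
d_z\bigl(\beta_1+m'r(z)\bigr)&=m'd_zF(z),& d_y\bigl(\beta_2-m'r(y)\bigr)&=-m'd_yF(y).
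\end{align*}
By~\eqref{product}, the function $WV-\alpha_1-\beta_1$ depends only on $y$, while $WV-\alpha_2-\beta_2$ is annihilated by $\partial_y$. Subtracting one from the other and applying Lemma~\ref{splitting}, we obtain $\alpha_1-\alpha_2=u(x)+v(y)$. Hence, $\alpha=\alpha_1-v(y)=\alpha_2+u(x)$ satisfies both equations~\eqref{wall} with $m$ in place of $\one_E$.

It remains to check integrality. Apply~\eqref{chain} to $\psi(t)=e^{2\pi i(t+1/2)}-1$. It shows that $e^{2\pi im(\kappa+1/2)}$ has the same logarithmic derivative as $e^{2\pi i(\alpha+m\kappa)}$ along $x$-circles, and as $e^{-2\pi i(\alpha-m\kappa)}$ along $y$-circles. Therefore, $e^{2\pi i(\alpha-m/2)}=e^{2\pi i(\alpha+m/2)}$ is constant on $G$. After subtracting a constant, $\alpha$ is the desired potential.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{level}]
If an $A$-wall satisfies $E=E^*$, then $W$ and $-W^*$ are both its potentials, and so $W+W^*$ is a constant integer. We call such a wall \textit{odd} or \textit{even} according to the parity of this integer, which does not depend on the choice of $W$. Parity is additive under disjoint unions. The wall $A$ is odd, while the union of two disjoint walls $D$ and $D^*$ is even. In particular, a null set is even.

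By the third part of Lemma~\ref{walls}, the intersection of a decreasing sequence of odd walls is odd. Hence, there is an odd $A$-wall $E$ that is minimal up to null sets. Indeed, fix a probability measure equivalent to the Haar measure, and at the $k$-th step pass to an odd subwall whose measure is within $1/k$ of the infimum. Choose the potential of $E$ so that $W+W^*=1$. Its truncation to $[0,1]$ shows that $E\cap\{W=\frac12\}$ is odd. By minimality, $W$ takes values in $\{0,\frac12,1\}$, and $E=\{W=\frac12\}$. In the same way, we choose a minimal odd $B$-wall $E'$ with potential $V$.

For $j=0,1$, put $E_j=E\cap\{V=j\}$. Applying Lemma~\ref{cut} twice, we see that the four sets $E_j\cap E_k^*$ are walls. They partition $E$, and the two of them with $j\neq k$ are exchanged by the star, so their union is even. Thus one of the two walls $E_j\cap E_j^*$ is odd, and by minimality it equals $E$. In other words, $V$ takes a constant value $v\in\{0,1\}$ on $E$. Similarly, $W$ takes a constant value $w\in\{0,1\}$ on $E'$.

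Now we apply~\eqref{product} to the potentials $W-w$ and $V-v$, for which $m=m'=0$. It follows that $(W-w)(V-v)$ is constant. This product vanishes on $E$, which has positive measure, and so
\[
G=\{W=w\}\cup\{V=v\}.
\]
Let $K\subset G$ be the compact group of rotations about the circumcenter of $T$. It contains a half-turn that exchanges $x_0$ and $y_0$. Right multiplication by this half-turn preserves the measure on each coset $gK$ and exchanges $\{W=0\}$ with $\{W=1\}$. Hence, $\{W=w\}$ occupies at most half of almost every coset, and less than half if $E$ meets this coset in positive measure. A half-turn that exchanges $z_0$ and $y_0$ shows that $\{V=v\}$ also occupies at most half. Therefore, $E$ is a null set, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{transfer}}

One direction is simple. If a Borel coloring weakly avoids $T$, then almost every rigid motion of a given finite set contains no monochromatic copy of $T$. So every finite set has a suitable $k$-coloring, and $\chi(\R^3,T)\le k$ by compactness.

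For the other direction, we regard countable subfields of $\mathbb C$ as discrete additive groups. The elements of modulus one act on such a field, and thus on its characters, by \textit{rotations}. We call a character \textit{continuous} if it is continuous in the Euclidean topology. We use the following result \cite[Theorem~2.3]{OpenAI} on the field $\Alg$ of algebraic numbers.

\begin{Theorem}\label{rigidity}
A rotation-invariant Borel probability measure on the character group of $\Alg$ that gives zero mass to the set of continuous characters is the Haar measure.
\end{Theorem}

The coordinates of $T$ may be transcendental, so we need a larger field. Let $\F$ be the countable field of all reals that are algebraic over these coordinates. Put $\Pi=\F+i\F$ and $\mathbb U=\{u\in\Pi:|u|=1\}$. Note that every element of $\Pi$ of modulus at most $2$ is a sum of two elements of $\mathbb U$.

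\begin{Lemma}\label{subspace}
Let $L$ be a random $\Alg$-linear subspace of $\Pi$ whose law is invariant under $\mathbb U$. Then almost surely $L=\{0\}$ or $L=\Pi$.
\end{Lemma}

\begin{proof}
Fix $w\in\Pi$ and $\rho\in\mathbb U$. Since $\mathbb U$ spans $\Pi$, it suffices to show that $w\in L$ almost surely implies $\rho w\in L$. This is clear for algebraic $\rho$, so let $\rho=(t-i)/(t+i)$ with a transcendental $t\in\F$. For $j\ge1$, put
\[
\alpha_j=j+ij^2,\qquad u_j=\frac{t-\alpha_j}{t-\bar\alpha_j}\in\mathbb U.
\]
No four of the points $\alpha_j$ lie on a line or on a circle, since the abscissas of four concyclic points of this parabola add up to zero. A comparison of residues gives
\begin{equation}\label{fractions}
(\bar\alpha_j-\alpha_k)(u_j/u_k-1)=\overline{(\alpha_j-\alpha_k)}\,(u_j-1)+(\alpha_j-\alpha_k)(u_k^{-1}-1).
\end{equation}

Let $e(u)$ be the indicator of the event $uw\in L$. Suppose that $e(1)=1$. If $j\ne k$ and $e(u_j/u_k)=1$, then~\eqref{fractions} shows that $u_jw$ and $u_k^{-1}w$ are proportional in $\Pi/L$ with the factor $-(\alpha_j-\alpha_k)/\overline{(\alpha_j-\alpha_k)}$. We call such a pair $(j,k)$ \textit{bad} if these two vectors of $\Pi/L$ are non-zero. The bipartite graph of bad pairs has no four-cycles, because a four-cycle would make the cross-ratio of four distinct points $\alpha_j$ real. By the K\H{o}v\'ari--S\'os--Tur\'an bound, there are only $O(M^{3/2})$ bad pairs with $j,k\le M$.

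Let $S$ and $S'$ be the averages of $e(u_j)$ and of $e(u_j^{-1})$ over $j\le M$. By the invariance and the previous paragraph,
\[
\mathbb ES^2=\mathbb ES'^2=\frac1{M^2}\sum_{j,k\le M}\mathbb E\,e(1)e(u_j/u_k)\le\mathbb E\,e(1)SS'+o(1)\le\tfrac12\mathbb E\,e(1)S^2+\tfrac12\mathbb ES'^2+o(1).
\]
Hence, $\mathbb E(1-e(1))S^2\to0$, and so $\mathbb E(1-e(1))S\to0$. Since all the events $uw\in L$ have the same probability, we conclude that $\mathbb P(e(u_j)\neq e(1))\to0$ along a subsequence.

By the Poincar\'e recurrence theorem, $w\in L$ almost surely implies $\rho^Nw\in L$ for some $N\ge2$. Fix $N$, and take $N$ distinct large indices $j$ from our subsequence. Outside an event of arbitrarily small probability, $w,\rho^Nw\in L$ implies $u_jw,u_j\rho^Nw\in L$ for all of them. Each $u_j$ is a fractional linear function of $\rho$ with algebraic coefficients, and the poles $a_j$ of these functions are finite and distinct. Thus $1/(\rho-a_j)$ is a $\Alg$-linear combination of $1$ and $u_j$, and so $L$ contains the $N$ elements
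\[
\frac{\rho^N-a_j^N}{\rho-a_j}\,w=\sum_{l=0}^{N-1}a_j^{N-1-l}\rho^lw.
\]
The Vandermonde matrix is invertible, and therefore $\rho w\in L$.
\end{proof}

\begin{Proposition}\label{extension}
Let $\mu$ be a finite $\mathbb U$-invariant measure on the character group of $\Pi$ that gives zero mass to the set of continuous characters. Then $\int\xi(w)\,d\mu(\xi)=0$ for all $w\neq0$.
\end{Proposition}

\begin{proof}
For a character $\xi$, let $L(\xi)$ be the set of $w\in\Pi$ such that $\lambda\mapsto\xi(\lambda w)$ is a continuous character of $\Alg$. This is a $\Alg$-linear subspace. By Lemma~\ref{subspace}, $\mu=\mu_0+\mu_1$, where the invariant measures $\mu_0$ and $\mu_1$ are carried by $\{L=\{0\}\}$ and $\{L=\Pi\}$, respectively. Theorem~\ref{rigidity}, applied to the restrictions of characters to $\Alg w$, shows that $\int\xi(w)\,d\mu_0=0$ for $w\neq0$.

If $\delta>0$ is rational and $|w|\le2\delta$, then $w=\delta u+\delta u'$ for some $u,u'\in\mathbb U$. So
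\[
\int|1-\xi(w)|\,d\mu_1\le2\int|1-\xi(\delta)|\,d\mu_1,
\]
which tends to zero with $\delta$. Thus the Fourier transform of $\mu_1$ extends to a continuous positive definite function on the plane. By Bochner's theorem, $\mu_1$ is carried by the continuous characters, and hence $\mu_1=0$.
\end{proof}

Now suppose that $\chi(\R^3,T)\le k$. We view $\F^3$ as the product of the horizontal plane $\Pi$ and the vertical line $\F$. The $k$-colorings of $\F^3$ without monochromatic copies of $T$ form a non-empty compact space $\Omega$. The translations by $\F^3$ and the rotations from $\mathbb U$ about the vertical axis generate a solvable group, and so $\Omega$ carries a probability measure invariant under all of them. Let $U_v$ be the translation operators on $L^2(\Omega)$, and let $f_i$ be the indicator that the origin has color $i$, so that $U_vf_i$ is the indicator that $v$ has color $i$.

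Let $\mathcal H_0$ consist of all $f\in L^2(\Omega)$ such that $U_vf\to f$ as $v\to0$, and define $\mathcal H_1\supset\mathcal H_0$ in the same way using only horizontal $v$. Both subspaces are closed and invariant under our group. Since $\mathcal H_0$ contains the constants and is closed under conjugation and taking absolute values, the orthogonal projection onto it is a conditional expectation, cf.~\cite[Lemma~4.1]{OpenAI}. So the projections $p_i$ of $f_i$ take values in $[0,1]$ and add up to one. Fix a color, drop its index, and write
\[
f=p+f'+f'',\qquad f'\in\mathcal H_1\ominus\mathcal H_0,\qquad f''\perp\mathcal H_1.
\]

\begin{Lemma}\label{average}
Let $\{x,y,z\}\subset\F^3$ be a copy of $T$, with its vertices in any order, such that the line $yz$ is not vertical. Then $U_xp$ is a limit of convex combinations of the functions $U_{x'}f$, where the points $x'\in\F^3$ are obtained from $x$ by arbitrarily small rotations about $yz$.
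\end{Lemma}

\begin{proof}
First, we consider $f''$. It is fixed by $\mathbb U$, so its spectral measure for the horizontal translations is invariant. The spectral projection of $f''$ to the continuous characters lies in $\mathcal H_1$, and hence it vanishes. By Proposition~\ref{extension}, the horizontal translates of $f''$ are pairwise orthogonal. For $w\neq0$, the number $\langle U_{(uw,0)}f'',U_{(0,t)}f''\rangle$ does not depend on $u\in\mathbb U$, and so it is zero by Bessel's inequality. Thus $U_vf''\perp U_{v'}f''$ unless $v-v'$ is vertical.

Second, we consider $f'$. Let $g_\delta$ be the element of least norm in the closed convex hull of the functions $U_{(0,t)}f'$ with $|t|\le\delta$. By the parallelogram law,
\[
\|g_\delta-U_{(0,s)}g_\delta\|^2\le4\bigl(\|g_\delta\|^2-\|g_{\delta+|s|}\|^2\bigr).
\]
If the monotone function $\|g_\delta\|$ is continuous at $\delta$, then $g_\delta$ is continuous under vertical translations. It also lies in $\mathcal H_1\ominus\mathcal H_0$, and so $g_\delta=0$. By monotonicity, this holds for all $\delta>0$. Hence, there are finitely many convex weights $\lambda_t$, with $|t|\le\delta$, such that $\|\sum\lambda_tU_{(0,t)}f'\|\le\delta$. We can also ensure that all $\lambda_t\le\delta$, by starting from $\delta/2$ and averaging over many small vertical shifts.

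The point $x$ moves along a non-horizontal circle. Since $U_xp$ is continuous in $x$, we may assume that $x$ is not its highest or lowest point. For small $t\in\F$, let $x_t$ be the nearby point of this circle whose height exceeds that of $x$ by $t$. It belongs to $\F^3$. As $\delta\to0$, we have $\sum\lambda_tU_{x_t}p\to U_xp$ by continuity, and $\sum\lambda_tU_{x_t}f'\to0$ by horizontal continuity. Finally, a vertical line meets the circle at most twice, and so $\|\sum\lambda_tU_{x_t}f''\|^2\le2\delta$.
\end{proof}

For every copy $(x,y,z)$ in $\F^3$, we have $\mathbb E(U_xf\cdot U_yf\cdot U_zf)=0$. Let us consider only the copies without vertical sides, a property preserved by small rotations. Lemma~\ref{average} allows us to replace $f$ with $p$ in the first factor for all such copies, then in the second one, and then in the third one. The map $v\mapsto U_vp$ is uniformly continuous, so it extends to $\R^3$, and the copies we have considered are dense in $G$. Therefore,
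\[
\mathbb E(U_xp_i\cdot U_yp_i\cdot U_zp_i)=0
\]
for every color $i$ and every copy of $T$ in $\R^3$.

Being continuous, the maps $v\mapsto U_vp_i$ have jointly Borel versions $p_i(v,\omega)\ge0$ on $\R^3\times\Omega$. By Fubini's theorem, there is an $\omega$ such that $\sum_ip_i(v,\omega)=1$ for almost all $v$, and $p_i(x,\omega)p_i(y,\omega)p_i(z,\omega)=0$ for all $i$ and almost all copies. We give each point $v$ the first color $i$ with $p_i(v,\omega)>0$, and the remaining null set any fixed color. This coloring weakly avoids $T$, which completes the proof of Theorem~\ref{transfer}, and thus of Theorem~\ref{main}.

\section{Concluding remarks}

We close with several questions that our arguments do not answer.

\vspace{1mm}
\noindent\textbf{More colors.} Theorem~\ref{main} and the known bound $\chi(\R^3)\le15$, see~\cite{Coulson}, give $4\le\chi(\R^3,T)\le15$ for every non-degenerate $T$. We do not know whether the value $4$ is attained. With four colors, the construction from Proposition~\ref{layers} would at best produce a map to a two-sphere, which has no real-valued lift.

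\vspace{1mm}
\noindent\textbf{Finite witnesses.} By compactness, for every non-degenerate $T$, some finite subset of $\R^3$ already contains a monochromatic copy of $T$ in each of its three-colorings. Our proof gives no bound on its size. Must this size grow as the triangle flattens?

\vspace{1mm}
\noindent\textbf{Degenerate triangles.} For three collinear points, the circles used in all our arguments shrink to points. Four colors suffice to avoid three equally spaced collinear points in every dimension~\cite{ERT1}, and it would be interesting to determine which collinear triples can be avoided with three colors in $\R^3$.

\end{document}
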